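\documentclass[12pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[round]{natbib}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\Menu}{\mathcal{M}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}

\title{Menus Separate Truthful from Non-Truthful\\ Auctions for Submodular Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A truthful auction can be described to a bidder by first computing her menu of priced bundles from the other bids, and then letting her choose from it.
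We show that with two submodular bidders, any deterministic truthful auction that guarantees a $2/3+\varepsilon$ fraction of the optimal welfare must store exponentially many bits between these two steps.
It follows that such an auction needs $e^{\Omega(\varepsilon^3 m)}$ bits of communication on $m$ items.
Since a non-truthful protocol guarantees $3/4$ with polynomial communication, this separates truthful from non-truthful communication for submodular valuations.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Auction designers would like a mechanism to be truthful, to allocate well, and to ask little of its bidders.
When bidders have values for bundles of $m$ items, any two of these goals are attainable.
The VCG mechanism is truthful and optimal, but needs communication exponential in $m$.
Selling all items as one bundle is truthful and cheap, but can allocate poorly.
And for \emph{submodular} valuations, the standard model of diminishing marginal values, there are protocols that obtain a large constant fraction of the optimal welfare with polynomial communication, but are not truthful.

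In this paper, we ask whether truthfulness itself has a cost for submodular bidders, once communication is limited.
Such a cost was first established by \citet{AKSW20}, for two bidders in the larger class of XOS valuations.
\citet{RTWZ24} established one for domains that include single-minded bidders, and listed submodular valuations among the open cases.
To our knowledge, the only published limits for submodular bidders in this model are those that bind all protocols, truthful or not: $17/18$ for two bidders, and $1-1/(2e)\approx0.816$ for many bidders \citep{DV13}.

We show that truthfulness does have a cost.
We state our argument in terms of \emph{menu descriptions}, studied for matching mechanisms by \citet*{GHT}.
A menu description uses the other players' reports to compute one player's menu, and only afterwards looks at her own report.
Their impossibility theorem examines the moment between these two steps.
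If the rest of the outcome is still to be computed, then the description must at this moment remember how that outcome would respond to \emph{each} report she might make.
Counting the possible patterns of responses bounds its memory from below.
A similar count arises in auctions, where it turns out that a welfare guarantee forces such a pattern into the menu itself.

We present three results.
The first is an exponential lower bound on the memory of menu descriptions of any truthful auction that beats $2/3$.
The second, which adapts an argument of \citet{D16}, shows that auctions with low communication have few menus, up to rounding.
The third combines these into the separation.

To see where $2/3$ comes from, consider two bidders, Alice and Bob.
There is one large item $z$ and a block of many small items.
Alice has value about $1$ for $z$, and value $1$ for a sparse subset $T$ of the block.
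Bob has value $1$ spread evenly over the block, and some value $b$ for $z$.
The optimal welfare is about $3$ or more, so to beat $2/3$ an auction must do two things.
It must sell $z$, and whenever Alice gets $z$, it must give Bob a bundle that is tailored to $T$.
Now let $b$ grow until Bob starts buying $z$.
The exact point at which he does so depends on his exact value for the tailored bundle.
As $z$ may not go unsold, Alice has to stop buying it at the very same point.
But her menu is computed without knowing $T$, so it has to reflect Bob's exact values for exponentially many bundles.

In Section~\ref{sec:prelims}, we define auctions, communication, and menus.

In Section~\ref{sec:memory}, we state our first result, Theorem~\ref{thm:menus}, which makes the above argument precise.
It places no restriction on communication or computation, and it uses the welfare guarantee only when Alice is additive and Bob is nearly additive.

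In Section~\ref{sec:few}, we prove our second result, Proposition~\ref{prop:few}.

In Section~\ref{sec:separation}, we prove our third result, Theorem~\ref{thm:main}: for any number $n\ge2$ of submodular bidders, a deterministic truthful auction with ratio $2/3+\varepsilon$ needs $e^{\Omega(\varepsilon^3m)}$ bits of communication.
This is strictly below what non-truthful protocols achieve for each $n\in\{2,3,4,5\}$.

Table~\ref{tab:summary} places the bound among known ones.
Section~\ref{sec:related} reviews related work, and Section~\ref{sec:discussion} discusses what remains open.

\begin{table}[ht]
\caption{Welfare ratios for two submodular bidders, with polynomial communication}
\label{tab:summary}
\centering\small
\begin{tabular}{lll}
\toprule
 & Achievable & Cannot be beaten by a constant\\
\midrule
All protocols & $13/17\approx0.765$ & $17/18\approx0.944$\\
Deterministic truthful, previously & $1/2$ & $17/18\approx0.944$\\
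Deterministic truthful, this paper & $1/2$ & $\mathbf{2/3}$\\
\bottomrule
\end{tabular}

\smallskip
{\footnotesize\textbf{Note:} The ratio $13/17$ is due to \citet{FV10}, and $17/18$ to \citet{DV13}. The ratio $1/2$ is that of the second-price auction on the grand bundle.\par}
\end{table}

\section{Preliminaries}
\label{sec:prelims}

\subsection{Auctions}

There are $n$ bidders and a set $M$ of $m$ items.
A \emph{valuation} is a monotone function $v$ on subsets of $M$ with $v(\emptyset)=0$.
It is \emph{submodular} if
\[
v(S\cup\{x\})+v(S\cup\{y\})\ \ge\ v(S)+v(S\cup\{x,y\})
\]
for every $S$ and all distinct $x,y\notin S$.
Communication bounds require finite precision, so we call a valuation \emph{admissible} if it is submodular and its values are integers no larger than $4^m$.
Our lower bounds hold on every domain that contains the admissible valuations.

\begin{definition}[Mechanism]
A (deterministic) \emph{mechanism} maps each profile of admissible valuations to disjoint bundles $S_1,\dots,S_n$ and real payments $p_1,\dots,p_n$.
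Items may be left unsold.
The mechanism is \emph{truthful} if, whatever the others report, each bidder $i$ maximizes $v_i(S_i)-p_i$ by reporting $v_i$.
It is \emph{$\rho$-approximate} if at every profile, the welfare $\sum_i v_i(S_i)$ is at least $\rho$ times the largest welfare of any allocation.
\end{definition}

When there are two bidders, we call them Alice and Bob, and write $u$ for Alice's valuation and $v$ for Bob's.

To keep formulas readable, Sections~\ref{sec:memory} and~\ref{sec:few} and Appendix~\ref{app:proof} measure money in units of a positive integer $\Lambda$ with $3\Lambda\le2^m$.
In these units, every submodular valuation whose values are multiples of $1/\Lambda$ and are at most $3\cdot2^m$ is admissible.

\subsection{Communication}

We use the standard blackboard model.
Each bidder knows only her own valuation, the bidders write bits according to a deterministic protocol, and the transcript determines the bundles and the payments.
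The \emph{communication complexity} of a mechanism is the least worst-case number of bits written by a protocol that computes it.
Truthfulness is a property of the mechanism and not of the protocol; this is the usual ex-post notion, as in \citet{AKSW20} and \citet{RTWZ24}.

We need two facts about a two-bidder protocol that writes at most $C$ bits.
It has at most $2^C$ transcripts.
And it has the \emph{rectangle property}: if $(u,v)$ and $(u',v')$ produce the same transcript, then $(u,v')$ produces it too.

\subsection{Menus and Menu Descriptions}

Fix a truthful two-bidder mechanism.

\begin{definition}[Menu]
Alice's \emph{menu} $\Menu(v)$ is the set of all pairs $(S,p)$ such that, when Bob reports $v$, some report of hers gets her the bundle $S$ for the payment $p$.
Bob's menu is defined symmetrically.
\end{definition}

Truthfulness says exactly that each bidder receives a utility-maximizing entry of her menu \citep{Hammond79}.
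We assume nothing about how ties are broken.

\begin{definition}[Menu description; \citealp{GHT}]
A \emph{menu description} for Alice is a procedure with two steps:
\begin{itemize}
\item[] \textbf{Step (1)} reads only $v$, and ends in a state that determines $\Menu(v)$.
\item[] \textbf{Step (2)} reads $u$, and gives Alice a best entry of $\Menu(v)$.
\end{itemize}
Its \emph{memory} is the base-$2$ logarithm of the number of states in which Step~(1) can end.
\end{definition}

Menus can differ in immaterial ways, for example by a constant added to all payments.
We therefore compare them by what they are worth to Alice.
Let $p_{\min}(v)$ be the smallest payment in $\Menu(v)$, and let
\[
W_v(u)\ =\ \max_{(S,p)\in\Menu(v)}\bigl(u(S)-p\bigr)\ +\ p_{\min}(v).
\]
Thus $W_v(u)$ is Alice's utility at the profile $(u,v)$, plus $p_{\min}(v)$.

\begin{definition}[Distinguishable valuations]
Two valuations $v,v'$ of Bob are \emph{$\theta$-distinguishable} if $|W_v(u)-W_{v'}(u)|\ge\theta$ for some admissible $u$ with $u(M)\le2$.
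\end{definition}

\section{An Impossibility Result for Menu Descriptions}
\label{sec:memory}

Our first result says that beating $2/3$ requires doubly exponentially many menus, which moreover differ from one another by an inverse polynomial amount.

\begin{theorem}
\label{thm:menus}
Let $q\ge6$ and $r\ge1$ be integers, and let $m=rq+1$.
Set
\[
\Lambda=24q^2m^2(m-1),\qquad \theta=\frac1{24q^2m^2},\qquad K=\frac{e^{18r/q^2}}{96qm^2},
\]
and suppose that $3\Lambda\le2^m$.
In every truthful $(2/3+2/q)$-approximate mechanism for two bidders and $m$ items, Bob has at least $2^K$ pairwise $\theta$-distinguishable valuations.
In particular, every menu description for Alice has memory at least $K$.
\end{theorem}

The proof is in Appendix~\ref{app:proof}.
It constructs a list of at least $K$ sets $T$ that Alice might want, and one valuation $v_J$ of Bob for each subset $J$ of this list.
Each $v_J$ is obtained from a common base valuation by raising Bob's value for a few bundles by a tiny amount.
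The construction has two properties:
\begin{itemize}
\item[(A)] For each $T$ on the list, whether $T\in J$ decides who gets the large item $z$ when Alice wants $T$.
\item[(B)] Since Alice gets $z$ only by choosing it from her menu, her menu reveals $J$.
\end{itemize}

The theorem is a statement about the mechanism alone, and Step~(1) may use unlimited computation.
It is also robust: the bound on memory holds even if the state is only required to determine $W_v(u)$, for $u(M)\le2$, up to an error smaller than $\theta/2$.

\section{A Bound on the Menus of Low-Communication Auctions}
\label{sec:few}

Our second result goes in the opposite direction.
\citet{D16} proved that in rich domains, a truthful mechanism with low communication has few menus.
For submodular valuations, his bound grows with the number of distinct prices, which we do not wish to restrict.
We therefore prove a version for rounded menus.
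The argument is his in outline, and the test valuations are modeled on those of \citet{D11}.

\begin{proposition}
\label{prop:few}
Consider a truthful two-bidder mechanism with communication complexity $C$, and let $\theta>0$ be such that $2/\theta$ is an integer.
Every set of pairwise $\theta$-distinguishable valuations of Bob has size at most $2^{C(2/\theta+2)}$.
\end{proposition}

\begin{proof}
For a valuation $v$ of Bob, let
\[
P_v(S)=\min\{\,p-p_{\min}(v)\ :\ (X,p)\in\Menu(v),\ X\supseteq S\,\},
\]
with $P_v(S)=\infty$ if there is no such entry.
The function $P_v$ is monotone, and $P_v(\emptyset)=0$.
Because valuations are monotone,
\begin{equation}
\label{eq:W}
W_v(u)=\max_{S\subseteq M}\bigl(u(S)-P_v(S)\bigr)\qquad\text{for every admissible $u$.}
\end{equation}

For each level $\lambda\in\{0,\theta,2\theta,\dots,2\}$, let $\G_{v,\lambda}=\{S: P_v(S)>\lambda\}$.
This family is closed under taking supersets and does not contain $\emptyset$.
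With $\Gamma=3\cdot2^m$, define
\[
D(S)=2^{-|S|}\,\one[S\notin\G_{v,\lambda}],\qquad w_{v,\lambda}(S)=\Gamma\,\bigl(1-D(S)\bigr).
\]
We check that $w_{v,\lambda}$ is admissible.
It is monotone, vanishes at $\emptyset$, and has integer values no larger than $\Gamma$.
For submodularity we need
\[
D(S)+D(S\cup\{x,y\})\ \ge\ D(S\cup\{x\})+D(S\cup\{y\}).
\]
If $S\in\G_{v,\lambda}$, then all four terms are zero.
Otherwise, $D(S)=2^{-|S|}$, and each term on the right is at most half of this.

Next, we claim that
\begin{equation}
\label{eq:test}
W_v(w_{v,\lambda})<\Gamma-\lambda .
\end{equation}
Indeed, a set in $\G_{v,\lambda}$ has value $\Gamma$ and price above $\lambda$.
Any other set has value at most $\Gamma-3<\Gamma-\lambda$ and a nonnegative price.

Fix a protocol that writes at most $C$ bits.
The \emph{signature} of $v$ is the list consisting of the transcript on $(0,v)$, where $0$ is the zero valuation, and the transcripts on $(w_{v,\lambda},v)$ for all levels $\lambda$.
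There are at most $2^{C(2/\theta+2)}$ signatures.
It suffices to show that two valuations $v,v'$ with the same signature are not $\theta$-distinguishable.

With the zero valuation, Alice receives a cheapest entry of her menu.
Her payment is determined by the transcript, so $p_{\min}(v)=p_{\min}(v')$.
Now fix a level $\lambda$.
By the rectangle property, $(w_{v,\lambda},v')$ and $(w_{v,\lambda},v)$ produce the same transcript, and so give Alice the same bundle and payment.
Hence $W_{v'}(w_{v,\lambda})=W_v(w_{v,\lambda})$.
By \eqref{eq:W} and \eqref{eq:test}, every $S\in\G_{v,\lambda}$ satisfies
\[
\Gamma-P_{v'}(S)\ \le\ W_{v'}(w_{v,\lambda})\ <\ \Gamma-\lambda ,
\]
so $S\in\G_{v',\lambda}$.
Exchanging $v$ and $v'$ gives $\G_{v,\lambda}=\G_{v',\lambda}$.

This holds for every level.
So for each $S$, the prices $P_v(S)$ and $P_{v'}(S)$ either both exceed $2$, or are both at most $2$ and differ by less than $\theta$.
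If $u(M)\le2$, then a set with price above $2$ is worse than $\emptyset$ in \eqref{eq:W}, and can be ignored.
Therefore $|W_v(u)-W_{v'}(u)|<\theta$.
\end{proof}

\section{A Separation for Submodular Bidders}
\label{sec:separation}

Our third result follows by comparing the two counts.

\begin{theorem}
\label{thm:main}
Fix $\varepsilon\in(0,1/3]$.
For all sufficiently large $m$ and every $n\ge2$, every deterministic truthful $(2/3+\varepsilon)$-approximate mechanism for $n$ submodular bidders and $m$ items has communication complexity at least $e^{\varepsilon^3m/2}$.
\end{theorem}

\begin{proof}
Let $q=\lceil2/\varepsilon\rceil$, so that $6\le q\le3/\varepsilon$ and $2/q\le\varepsilon$.
Let $r=\lfloor(m-1)/q\rfloor$ and $m'=rq+1$.
Fix the valuations of all but two bidders to be zero, and let the two remaining bidders ignore all but the first $m'$ items.
This gives a truthful $(2/3+2/q)$-approximate mechanism for two bidders and $m'$ items.
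Its communication complexity $C$ is at most that of the original mechanism.

Take $\Lambda$, $\theta$, and $K$ from Theorem~\ref{thm:menus}, with $m'$ items.
For large $m$ we have $3\Lambda\le2^{m'}$.
Theorem~\ref{thm:menus} and Proposition~\ref{prop:few} give $K\le C(2/\theta+2)\le 50q^2m^2\,C$.
Since $r\ge m/q-1$,
\[
C\ \ge\ \frac{e^{18r/q^2}}{4800\,q^3m^4}\ \ge\ \frac{e^{2\varepsilon^3m/3-1}}{4800\,q^3m^4}.
\]
For large $m$, this is at least $e^{\varepsilon^3m/2}$.
\end{proof}

For $n$ submodular bidders, there is a deterministic non-truthful protocol with communication polynomial in $n$ and $m$ that is $\bigl(1-(1-1/n)^n\bigr)$-approximate (\citealp{DS06,Feige09}; see Remark~\ref{rem:upper}).
For $n=2,3,4,5$, this ratio is $3/4$, $19/27$, $175/256$, and $2101/3125$, and each of these exceeds $2/3$.

\begin{corollary}
\label{cor:separation}
For each $n\in\{2,3,4,5\}$, there is a ratio that a deterministic protocol for $n$ submodular bidders achieves with polynomial communication, and that no deterministic truthful mechanism achieves with communication $2^{o(m)}$.
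\end{corollary}

For two bidders, Theorem~\ref{thm:main} rules out the combination of four requirements: truthfulness, low communication, a ratio above $2/3$, and the submodular domain.
Relaxing any one of them makes the rest attainable.
Without truthfulness, the protocol above gives $3/4$.
Without a limit on communication, VCG is optimal.
At ratio $1/2$, the second-price auction on the grand bundle suffices.
And on the additive domain, selling each item in its own second-price auction is truthful, cheap, and optimal.

\section{Related work}
\label{sec:related}

We take the notion of a menu description from \citet{GHT}.
They show that a description of Deferred Acceptance that reads preferences in proposal order, and computes one applicant's menu on the way to the full matching, needs quadratic memory.
Their proof builds many profiles of the other applicants, each of which makes the matching depend on her report in a different way.
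\citet{GT24} study the complexity of such dependences in their own right.
Our count is similar, and concerns the dependence of Bob's choice on Alice's report.
In their setting, this dependence must be remembered because the description has to output the whole matching.
In ours, the welfare guarantee ties Bob's choice to Alice's, so that even her menu alone must record it.

The communication complexity of combinatorial auctions was first studied by \citet{NS06}.
The use of menus for bounding the communication of truthful auctions is due to \citet{D16}, who also showed that a truthful two-bidder auction yields a simultaneous protocol.
\citet{AKSW20} used this reduction to prove a limit of $3/4-1/240$ for two XOS bidders.
Their bound does not apply to the smaller submodular class.
The reduction also cannot reach $2/3$, since \citet{BMW18} give a simultaneous protocol with ratio close to $23/32$ for two XOS bidders.
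Our proof uses more than the existence of short menus: it also uses that each bidder chooses from her menu exactly optimally.

The closest earlier argument is that of \citet{RTWZ24}.
They add a single-minded bidder to the domain, and show that the price offered to her for her bundle reveals information about the other bidders that is expensive to communicate.
We similarly read information off a price.
The difference is that our price is for a single item, so no complementarities are needed, and that what it reveals is the other bidder's exact point of indifference.

Stronger limits for submodular bidders are known in more restrictive models.
These include maximal-in-range mechanisms \citep{DSS15,QW24} and mechanisms that only ask value queries \citep{D11}.
There are also lower bounds under the stronger requirement that following the protocol be a dominant strategy \citep{DRV22,Qiu26}.
None of these applies to general ex-post truthful mechanisms.
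On the positive side, \citet{Qiu26} gives a randomized, universally truthful mechanism for two submodular bidders with ratio about $0.618$, and \citet{AKS21} give a randomized mechanism for many bidders that loses only a factor polynomial in $\log\log m$.

\section{Discussion}
\label{sec:discussion}

Our results answer the question of whether truthfulness has a cost in communication for submodular bidders.
They do not determine how large the cost is.
For two bidders, the best ratio of a deterministic truthful mechanism with polynomial communication lies between $1/2$ and $2/3$, and we do not know where.
For six or more bidders, Theorem~\ref{thm:main} still improves on the limits of \citet{DV13}, but the protocol of Section~\ref{sec:separation} no longer beats $2/3$, so we claim no separation there.
Any protocol with a ratio above $2/3$ for a given $n$ would extend Corollary~\ref{cor:separation} to that $n$.

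Our argument also uses determinism in an essential way.
It places Bob very close to a threshold that is chosen with the mechanism in hand, and a randomized mechanism could make any given profile unlikely to be near its thresholds.

Finally, the obstacle we identify is exactness.
Our hard profiles are easy for an algorithm, since the bidders' additive parts already determine a nearly optimal allocation.
What is expensive is for two menus, each computed without one of the reports, to hand over a valuable item at precisely the same point.
The same obstacle may arise in other domains where one valuable resource is contested alongside many small ones.

\clearpage
\appendix
\part*{Appendix}

\section{Proof of the Impossibility Theorem for Menu Descriptions}
\label{app:proof}

This appendix proves Theorem~\ref{thm:menus}.
We define the valuations, record what the welfare guarantee forces on them, and select the list of sets.
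We then establish properties (A) and (B) of Section~\ref{sec:memory}.

Fix a truthful $(2/3+2/q)$-approximate mechanism, and let $q,r,m,\Lambda,\theta,K$ be as in the theorem.
Set
\[
k=m-1=rq,\qquad \eta=\frac1{2qm^2},\qquad L=\frac6\eta=12qm^2,\qquad \delta=e^{-18r/q^2}.
\]
Note that $2\theta L=1/q$ and $K=\eta/(48\delta)$.

\paragraph{The valuations.}
Write $M=\{z\}\cup B$, where the block $B$ has $k$ items and is divided into $r$ groups of size $q$.
A \emph{key} is a set $T\subseteq B$ that contains exactly one item of each group.
There are $q^r$ keys.

Let $a_\ell=1-1/q+2\theta\ell$ for $\ell=0,\dots,L$, so that $1-1/q\le a_\ell\le1$.
For a key $T$ and $a\in\{a_0,\dots,a_L\}$, Alice's valuation is the additive function
\[
u_{T,a}(S)=a\,\one[z\in S]+\frac{|S\cap T|}{r}.
\]
For a multiple $b$ of $\eta/4$ in $[0,4]$ and a family $\Y$ of nonempty subsets of $B$, Bob's valuation is
\[
v_{b,\Y}(S)=b\,\one[z\in S]+\frac{|S\cap B|}{k}+\eta\,g_\Y(S),
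\qquad g_\Y(S)=|S|\,(2m-|S|)+\one[S\in\Y].
\]
As in \citet{NS06}, the strictly concave term leaves room for an arbitrary small perturbation.

\begin{lemma}
\label{lem:admissible}
All of these valuations are admissible.
Moreover, $u_{T,a}(M)\le2$, and $0\le\eta\,g_\Y(S)\le1/q$ for every $S$.
\end{lemma}

\begin{proof}
The function $j\mapsto j(2m-j)$ has first differences at least $1$ on $\{0,\dots,m\}$, and second differences equal to $-2$.
The indicator $\one[S\in\Y]$ has first differences at least $-1$, and second differences at most $2$.
So $g_\Y$ is monotone and submodular.
It vanishes at $\emptyset$ because $\emptyset\notin\Y$.
Also $\eta\,g_\Y(S)\le\eta(m^2+1)\le1/q$.
Each of $1/q$, $1/r$, $1/k$, $2\theta$, and $\eta/4$ is a multiple of $1/\Lambda$, and all values are at most $6$.
\end{proof}

\paragraph{What the welfare guarantee forces.}
Say that a set $Y\subseteq B$ \emph{dodges} the key $T$ if
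\[
\frac{|Y\cap T|}{r}\ \le\ \frac{|Y|}{k}-\frac3q .
\]
A set that dodges some key is nonempty.

\begin{lemma}
\label{lem:dodge}
Each set $Y\subseteq B$ dodges at most $\delta q^r$ keys.
\end{lemma}

\begin{proof}
For a uniformly random key $T$, the count $|Y\cap T|$ is a sum of $r$ independent indicators, one per group.
Its mean is $|Y|/q=r|Y|/k$.
By Hoeffding's inequality, it falls below its mean by $3r/q$ or more with probability at most $\exp\bigl(-2(3r/q)^2/r\bigr)=\delta$.
\end{proof}

\begin{lemma}
\label{lem:forced}
At every profile $(u_{T,a},v_{b,\Y})$, the following hold.
\begin{itemize}
\item[(i)] One of the two bidders gets $z$. If $b=0$, it is Alice.
\item[(ii)] If Bob does not get $z$, then his bundle dodges $T$.
\item[(iii)] If $b=3$, then Bob gets $z$.
\end{itemize}
\end{lemma}

\begin{proof}
Giving $T\cup\{z\}$ to Alice and $B\setminus T$ to Bob has welfare at least $3-2/q$.
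So the welfare of the mechanism is at least
\begin{equation}
\label{eq:welfare}
\Bigl(\frac23+\frac2q\Bigr)\Bigl(3-\frac2q\Bigr)\ =\ 2+\frac{14}{3q}-\frac4{q^2}\ \ge\ 2+\frac4q ,
\end{equation}
where the last step uses $q\ge6$.

For (i), suppose that $z$ is unsold, or that $b=0$ and Bob gets $z$.
Then Alice's value is at most $1$ and Bob's is at most $1+1/q$, which contradicts \eqref{eq:welfare}.

For (ii), let $Y\subseteq B$ be Bob's bundle.
Alice's bundle is disjoint from $Y$, so the welfare is at most
\[
1+\Bigl(1-\frac{|Y\cap T|}{r}\Bigr)+\frac{|Y|}{k}+\frac1q .
\]
Comparing this with \eqref{eq:welfare} shows that $Y$ dodges $T$.

For (iii), giving $T$ to Alice and everything else to Bob has welfare at least $5-1/q$.
If Bob does not get $z$, then the welfare is at most $3+1/q$.
For $q\ge6$, this is less than $\frac23(5-1/q)$.
\end{proof}

\paragraph{Bob's thresholds.}
Fix $T$ and $a$, and consider Bob's menu when Alice reports $u_{T,a}$.
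By Lemma~\ref{lem:forced}(i) and (iii), it has entries whose bundle omits $z$ and entries whose bundle contains $z$.
Let $N(T,a)$ and $Z(T,a)$ be the largest values of $v_{0,\emptyset}(S)-p$ over entries $(S,p)$ of the first and the second kind, respectively.
Define the \emph{threshold}
\[
t(T,a)=N(T,a)-Z(T,a).
\]

Let $Y(T,a)$ be Bob's bundle at the profile $(u_{T,a},v_{0,\emptyset})$.
By Lemma~\ref{lem:forced}(i) and (ii), it omits $z$ and dodges $T$.
Since Bob receives a best entry, this entry attains $N(T,a)$, and $t(T,a)\ge0$.
With the valuation $v_{3,\emptyset}$ Bob gets $z$, so $Z(T,a)+3\ge N(T,a)$.
Thus
\begin{equation}
\label{eq:range}
0\le t(T,a)\le3 .
\end{equation}

The next lemma selects many keys whose thresholds are all slightly below one number $b$, and whose bundles do not interfere with each other.
It treats two nearby values of $a$ at once.
This is what will let us disregard how the mechanism breaks Alice's ties.

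\begin{lemma}
\label{lem:select}
There are a multiple $b$ of $\eta/4$ in $[0,4]$, a set $\K$ of at least $K$ keys, and values $a_T\in\{a_0,\dots,a_{L-1}\}$ for $T\in\K$, such that the following hold with $Y_T=Y(T,a_T)$.
\begin{itemize}
\item[(i)] For every $T\in\K$, we have $t(T,a_T+2\theta)<b<t(T,a_T)+\eta$.
\item[(ii)] For all distinct $T,T'\in\K$, the set $Y_{T'}$ does not dodge $T$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix any key $T$.
By \eqref{eq:range}, the $L$ differences $t(T,a_{\ell+1})-t(T,a_\ell)$ sum to at most $3$.
So one of them is at most $3/L=\eta/2$.
Let $a_T=a_\ell$ for such an index $\ell$, and let $Y_T=Y(T,a_T)$.
Let $b_T$ be the multiple of $\eta/4$ in the interval
\[
\bigl(\,t(T,a_T)+\eta/2,\ \ t(T,a_T)+3\eta/4\,\bigr].
\]
Then $t(T,a_T+2\theta)<b_T<t(T,a_T)+\eta$, and $0<b_T\le4$.

There are at most $16/\eta$ possible values of $b_T$.
Hence some value $b$ is shared by a set $\mathcal T$ of at least $\eta q^r/16$ keys, and (i) holds for all of them.

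Form a graph on $\mathcal T$ by joining distinct keys $T,T'$ whenever $Y_T$ dodges $T'$ or $Y_{T'}$ dodges $T$.
Let $d=\delta q^r$.
By Lemma~\ref{lem:dodge}, the graph has at most $d\,|\mathcal T|$ edges, so its average degree is at most $2d$.
The same lemma gives $d\ge1$, since $Y_T$ dodges $T$.
By Tur\'an's theorem, the graph has an independent set $\K$ with
\[
|\K|\ \ge\ \frac{|\mathcal T|}{2d+1}\ \ge\ \frac{\eta q^r/16}{3\delta q^r}\ =\ K .
\]
Independence is exactly (ii).
\end{proof}

\paragraph{The two properties.}
Fix $b$, $\K$, $a_T$, and $Y_T$ as in Lemma~\ref{lem:select}.
For $T\in\K$ and $J\subseteq\K$, write
\[
u_T^-=u_{T,a_T},\qquad u_T^+=u_{T,a_T+2\theta},\qquad v_J=v_{b,\{Y_T\,:\,T\in J\}} .
\]
Each $Y_T$ is a nonempty subset of $B$, so $v_J$ is one of the valuations defined above.
Compared with $v_{0,\emptyset}$, it adds $b$ to each bundle that contains $z$, adds $\eta$ to each bundle of the form $Y_T$ with $T\in J$, and changes nothing else.

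The following two lemmas are properties (A) and (B), respectively.

\begin{lemma}
\label{lem:A}
Let $J\subseteq\K$ and $T\in\K$.
If $T\in J$, then Alice gets $z$ at $(u_T^-,v_J)$.
If $T\notin J$, then Alice does not get $z$ at $(u_T^+,v_J)$.
\end{lemma}

\begin{proof}
Suppose that $T\in J$, and consider Bob's menu when Alice reports $u_T^-$.
Under $v_J$, the entry with bundle $Y_T$ gives him utility $N(T,a_T)+\eta$.
Every entry that contains $z$ gives him at most $Z(T,a_T)+b$.
This is strictly smaller, because $b<t(T,a_T)+\eta$.
So Bob does not get $z$, and by Lemma~\ref{lem:forced}(i), Alice does.

Now suppose that $T\notin J$, and let $a^+=a_T+2\theta$.
Assume for contradiction that at $(u_T^+,v_J)$, Bob's bundle $Y$ omits $z$.
By Lemma~\ref{lem:forced}(ii), $Y$ dodges $T$.
By Lemma~\ref{lem:select}(ii), $Y$ is therefore not one of the sets $Y_{T'}$ with $T'\in J$.
Hence $v_J(Y)=v_{0,\emptyset}(Y)$, and Bob's utility is at most $N(T,a^+)$.
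But his menu has an entry that contains $z$ and gives him $Z(T,a^+)+b$.
This is strictly larger, because $b>t(T,a^+)$, contradicting truthfulness.
So Bob gets $z$, and Alice does not.
\end{proof}

\begin{lemma}
\label{lem:B}
For all distinct $J,J'\subseteq\K$, the valuations $v_J$ and $v_{J'}$ are $\theta$-distinguishable.
\end{lemma}

\begin{proof}
Exchanging $J$ and $J'$ if necessary, take $T\in J\setminus J'$.
We use Lemma~\ref{lem:A} and the identity $u_T^+(S)=u_T^-(S)+2\theta\,\one[z\in S]$.

The best entry that Alice receives at $(u_T^-,v_J)$ contains $z$.
The same entry is worth $2\theta$ more to $u_T^+$, so
\[
W_{v_J}(u_T^+)\ \ge\ W_{v_J}(u_T^-)+2\theta .
\]
The best entry that she receives at $(u_T^+,v_{J'})$ omits $z$.
The same entry is worth just as much to $u_T^-$, so
\[
W_{v_{J'}}(u_T^-)\ \ge\ W_{v_{J'}}(u_T^+).
\]
Adding the two inequalities gives
\[
\bigl(W_{v_J}(u_T^+)-W_{v_{J'}}(u_T^+)\bigr)+\bigl(W_{v_{J'}}(u_T^-)-W_{v_J}(u_T^-)\bigr)\ \ge\ 2\theta .
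\]
One of the two terms is at least $\theta$.
Both $u_T^+$ and $u_T^-$ are admissible and have value at most $2$ for $M$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:menus}]
By Lemma~\ref{lem:B}, the valuations $v_J$ for $J\subseteq\K$ are pairwise $\theta$-distinguishable, and there are $2^{|\K|}\ge2^K$ of them.
The function $W_v$ is determined by $\Menu(v)$, so these valuations give Alice pairwise different menus.
Step~(1) of any menu description must therefore end in a different state for each of them.
\end{proof}

\section{Additional Proofs and Remarks}
\label{app:remarks}

\begin{remark}
\label{rem:upper}
We recall the protocol of \citet{DS06} used in Corollary~\ref{cor:separation}, and explain why it can be made deterministic.
The configuration linear program asks for a distribution over bundles for each bidder, such that each item is used with total probability at most $1$ and the total expected value is as large as possible.
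Its optimum is at least the optimal welfare.
An optimal solution of polynomial support can be found with polynomially many demand and value queries (see \citealp{Feige09}), and hence with polynomial communication.

For each bundle $S$ in her support, bidder $i$ announces a bid on each item of $S$, namely its marginal value when the items of $S$ are added in a fixed order.
These bids sum to $v_i(S)$.
By submodularity, their sum over any $S'\subseteq S$ is at most $v_i(S')$.
Draw the bidders' bundles independently, and give each item to its highest bid.
Fix an item and a number $\tau\ge0$, let $x_i$ be the probability that bidder $i$ bids more than $\tau$ on the item, and let $x=\sum_ix_i\le1$.
Some bid exceeds $\tau$ with probability
\[
1-\prod_i(1-x_i)\ \ge\ 1-(1-x/n)^n\ \ge\ \bigl(1-(1-1/n)^n\bigr)\,x .
\]
Integrating over $\tau$ and summing over items shows that the expected sum of the winning bids is at least $1-(1-1/n)^n$ times the optimum of the program.
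All bids are on the blackboard, so the protocol can output the draw with the largest sum of winning bids, without further communication.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} also bounds the cost of \emph{verifying} the outcome.
The proof of Proposition~\ref{prop:few} uses only that the profiles are covered by at most $2^C$ rectangles, on each of which Alice's bundle and payment are constant.
To see this, replace each transcript in the signature by the name of a rectangle that contains the corresponding profile.
Hence the same lower bound holds for nondeterministic communication.
\end{remark}

\end{document}
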